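# The Verlinde formula in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected almost simple group with Coxeter number $h$. On every smooth projective curve in characteristic $p>2h$, we prove that dominant line bundles on the stack of $G$-bundles, with any parahoric structure, have no higher cohomology and satisfy the Verlinde formula. The same holds for all parahoric Bruhat–Tits group schemes, outer forms included, once $p$ exceeds a constant depending only on $G$. There is no condition on the curve or the level. Some condition on $p$ is necessary.

## 1. Introduction

Let $G$ be a split, simply connected, almost simple group with Coxeter number $h$. Let $X$ be a connected smooth projective curve of genus $g$ over an algebraically closed field $k$. Let $\mathcal G$ be a parahoric Bruhat–Tits group scheme on $X$ whose generic fibre is a form of $G$.

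A line bundle on $\mathrm{Bun}_{\mathcal G}$ is *dominant* if its pullback to the affine flag variety at each point of $X$ has nonnegative degree on all Schubert curves. Pappas and Rapoport ask for the dimension of its space of sections and for its higher cohomology ([PR2, §3], [PR3, §8.2]).

**Theorem A.** *There is a constant $N(G)$, depending only on $G$, with the following property. Suppose that $k$ has characteristic $p$, and that either*

1. *the generic fibre of $\mathcal G$ is split and $p>2h$, or*
2. *$p>N(G)$.*

*Then $H^i(\mathrm{Bun}_{\mathcal G},L)=0$ for every dominant $L$ and every $i>0$.*

**Theorem B.** *Under the same hypotheses, $\dim H^0(\mathrm{Bun}_{\mathcal G},L)$ is the same as for a lift of the data to characteristic zero.*

The precise integral statement is Theorem 7.1. In particular, for $p>2h$, the generalized theta functions of level $\ell$ with parabolic weights $\lambda_1,\dots,\lambda_r$ form a space of dimension
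$$\sum_{\mu}S_{0\mu}^{\,2-2g-r}\,S_{\lambda_1\mu}\cdots S_{\lambda_r\mu}$$
on every curve. Here $\mu$ runs over the dominant weights of level $\ell$, and $S$ is the Kac–Peterson matrix.

**Proposition C.** *Both conclusions fail for $G=E_8$, $X=\mathbb P^1$ and suitable $(\mathcal G,L)$ when $p\in\{2,3,5\}$.*

### Previous results

In characteristic zero, the Verlinde formula on $\mathrm{Bun}_G$ comes from [TUY, BL, Fa1, KNR, LS], and the vanishing theorem is Teleman's [Te]. For Bruhat–Tits group schemes, see Hong–Kumar [HK], Deshpande–Mukhopadhyay [DM], Damiolini–Hong [DH] and Balaji–Pandey [BP]. Spreading out these results gives bounds on $p$ that depend on the genus and on other discrete data.

In a fixed positive characteristic, Faltings [Fa2] and Heinloth [He2] described the Picard group. Mehta–Ramadas [MR] proved Frobenius splitting in rank two for a *generic* curve and deduced the Verlinde formula there. Sun–Zhou [SZ] proved Frobenius splitting in rank $r$ for a generic curve when $p>3r$. To my knowledge, no earlier result covers all curves and all levels in one positive characteristic.

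The bound $2h$ is not claimed to be optimal, and the constant $N(G)$, needed only for outer forms, is not made explicit.

### Method

The Andersen–Haboush proof of Kempf vanishing uses the triviality of $F_*\omega^{(1-p)/2}$ on a flag variety [Ja, II.3–4]. On a stack of bundles with Iwahori structure at a point $x$, this bundle need not be trivial. However, it comes from a finite-dimensional representation of the gauge group of the affine curve $X\setminus x$.

Smooth affine curves are infinitesimally rigid. We deduce that if $\mathcal O$ is a direct summand of this bundle for the generic curve, then for *every* curve it is a summand of an iterated self-extension of the bundle (Proposition 4.2). This is the main new step. Its conclusion resembles Yobuko's quasi-$F$-splitting [Yo], and it suffices for vanishing.

The generic curve is treated by degeneration to genus zero, a strategy taken from [MR, SZ]. In genus zero we obtain the bound $2h$ from Gaudin operators and the Legendre equation. That choice is suggested by Mochizuki's admissible nilpotent indigenous bundles [Mo].

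## 2. Iwahori stacks

We treat the two cases of Theorem A together. In the *split case*, put $\Sigma=1$ and assume $p>2h$. In the *general case*, let $\Sigma\subset S_3$ be the group of pinned automorphisms of $G$, and assume $p>N(G)\ge 2h$. The constant is chosen in §§4–5. Sections 2 and 3 also hold in characteristic zero. We write $T$ for the maximal torus of $G$.

A *marked curve* $\xi=(X,D,\mathcal P)$ over a base consists of a smooth projective curve, a finite set $D$ of disjoint sections, and a $\Sigma$-torsor $\mathcal P$ on the stack of sixth roots along $D$. A marking is *unramified* if $\mathcal P$ is unramified there. We always assume that there are at least two unramified markings.

Let $\mathcal G_\xi$ be the quasi-split group $\mathcal P\times^\Sigma G$ on $X\setminus D$, extended by the standard Iwahori group scheme along $D$. Its stack of torsors $\mathcal X=\mathcal X_\xi$ is smooth over the base. Let $\omega$ be its relative canonical bundle.

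Each simple affine root $\alpha$ at a marking gives a $\mathbb P^1$-bundle $\pi_\alpha:\mathcal X\to\mathcal X_\alpha$, obtained by enlarging the Iwahori. We call its fibres *$\alpha$-lines* and write $\deg_\alpha$ for the degree on them. Thus $\deg_\alpha\omega=-2$. A line bundle is dominant if all these degrees are nonnegative. Otherwise it has no nonzero sections.

Let $T_y$ be the reductive quotient of the fibre of $\mathcal G_\xi$ at $y\in D$. A character $\eta$ of this torus gives a line bundle $\eta_y$. We choose signs so that $\deg_\alpha\eta_y=\langle\eta,\alpha^\vee\rangle$ for $\alpha$ at $y$. Its degrees at other markings are zero.

**Reduction to $\mathcal X_\xi$.** The generic fibre of $\mathcal G$ is quasi-split by Steinberg's theorem, so $\mathcal G$ agrees outside $D$ with some $\mathcal G_\xi$. Every parahoric contains a conjugate of the standard Iwahori, and conjugating a parahoric does not change the stack of torsors. Hence there is a fibration $\mathcal X_\xi\to\mathrm{Bun}_{\mathcal G}$ in products of flag varieties. Pullback preserves cohomology and dominance. It therefore suffices to treat $\mathcal X_\xi$, and we may add unramified markings freely.

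For a nonempty finite set $S\subset X$, let $\mathrm{Fl}_S$ be the product of the affine flag varieties at $S$. Let $H_S$ be the ind-group of sections of $\mathcal G_\xi$ over $X\setminus S$. We use three known facts over algebraically closed fields.

* **(F1)** $\mathrm{Fl}_S$ is the union of its Schubert varieties. These are normal and are resolved by Bott–Samelson towers of $\mathbb P^1$-bundles [Fa2, PR1].
* **(F2)** $\mathcal X=[H_S\backslash\mathrm{Fl}_S]$ [He2, Theorem 4]. In particular, $\mathcal X$ is irreducible and has only constant functions.
* **(F3)** There is an exact sequence $0\to\bigoplus_yX^*(T_y)\to\operatorname{Pic}\mathcal X\to\mathbb Z\to0$ [He2, Theorem 3].

**Lemma 2.1.** *A closed ind-subgroup of $H_S$ that contains the formal neighbourhood of the identity equals $H_S$.*

*Proof.* Such a subgroup contains the formal neighbourhood of each of its points, so it is open. It remains to show that $\pi=\pi_0(H_S)$ is trivial.

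By (F2) there is a natural $\pi$-torsor on $\mathcal X$. By (F1) it becomes trivial on $\mathrm{Fl}_{S'}$ for every $S'\supset S$. So $H_S\to\pi$ extends to a locally constant homomorphism $H_{S'}\to\pi$.

The generic fibre of $\mathcal G_\xi$ is quasi-split and simply connected. Its rational points are therefore generated by the unipotent radicals of two opposite Borel subgroups, which are affine spaces. Hence any point of $H_S$ is joined to the identity by a map $\mathbb A^1\to H_{S'}$ for some $S'$. Its image in $\pi$ is trivial. ∎

## 3. Asymptotic vanishing

### Weights

Let $\mathcal A_y\subset X_*(T_y)_{\mathbb R}$ be the open alcove at $y$, with the standard special vertex as origin. Put $\mathcal A=\prod_y\mathcal A_y$. Call $\mathbf a=(a_y)\in\mathcal A$ *tame* if all $ea_y$ are integral for some multiple $e$ of $6$ that is prime to $p$. Tame points are dense.

For such $\mathbf a$, let $\mathcal C$ be the stack of $e$-th roots along $D$, and put $\mathbf G=\mathcal P\times^\Sigma G$ on $\mathcal C$. We can write $\mathcal C=[Y/\Gamma]$, where $Y$ is a curve trivializing $\mathcal P$ and $|\Gamma|$ is prime to $p$. To do so, combine $\mathcal P$ with an abelian cover of exponent $e$.

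By [PR3, Theorem 1.3] (see also [BS]), $\mathcal X$ is the open and closed substack of $\mathbf G$-torsors on $\mathcal C$ with local types $a_y$. Write $E\mapsto E_{\mathbf a}$ for this identification. In a local trivialization of $E$, the adjoint lattice of $E_{\mathbf a}$ on $Y$ is $\operatorname{Ad}(u^{-ea_y})\mathfrak g[[u]]$. The automorphism group of the local type is $T_y$. Define
$$\Theta_{\mathbf a}=-\tfrac1{|\Gamma|}\,[\det R\Gamma(Y,\operatorname{ad}E_{\mathbf a})]\in\operatorname{Pic}(\mathcal X)_{\mathbb Q}.$$
Let $\kappa$ be the Killing form, and put $c_\alpha=\kappa(\alpha^\vee,\alpha^\vee)/2$.

**Lemma 3.1.** *For $\alpha$ at $y$, we have $\deg_\alpha\Theta_{\mathbf a}=c_\alpha\,\alpha(a_y)$. The map $\Theta$ extends affine-linearly to $\mathcal A$. Every $\mu\in\operatorname{Pic}(\mathcal X)_{\mathbb Q}$ with all degrees positive is a positive multiple of $\Theta_{\mathbf a(\mu)}$ for a unique rational point $\mathbf a(\mu)\in\mathcal A$.*

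*Proof.* The two $T_y$-fixed points of the standard $\alpha$-line correspond to the lattices at $a_y$ and at $s_\alpha a_y=a_y-\alpha(a_y)\alpha^\vee$. Up to sign, their relative determinant has weight
$$e\,\alpha(a_y)\sum_\beta\langle\beta,\alpha^\vee\rangle\beta=e\,\alpha(a_y)\,\kappa(\alpha^\vee,\cdot),$$
where $\beta$ runs over the roots of $G$. This is $e\,c_\alpha\alpha(a_y)$ times the tangent weight. There are $|\Gamma|/e$ points above $y$, and the inverse determinant bundle is nef. This proves the formula.

The simple affine roots at $y$ satisfy a single relation $\sum n_\alpha\alpha=1$, with $n_\alpha>0$. So the degree vectors of the $\Theta_{\mathbf a}$ span the space of $(d_\alpha)$ such that
$$\textstyle\sum_{\alpha\text{ at }y}n_\alpha d_\alpha/c_\alpha\quad\text{is independent of }y.\tag{3.1}$$
By (F3), the dimension of this space is the rank of $\operatorname{Pic}\mathcal X$. Hence the degrees identify $\operatorname{Pic}(\mathcal X)_{\mathbb Q}$ with it, and the remaining assertions follow. ∎

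Put
$$\delta(\mathbf a)=\sum_{y\text{ unramified}}\ \min_{\alpha\text{ at }y}\alpha(a_y),\qquad\delta(\mu)=\delta(\mathbf a(\mu)).$$
The contribution of $y$ to $\delta(\mu)$ is positive and depends only on the degrees of $\mu$ at $y$. If those degrees are all equal, it is at least $1/(3h)$.

### Stability

Let $\mathcal X^{ss}_{\mathbf a}$ be the locus where $E_{\mathbf a}$ is semistable on $Y$. A proper parabolic subgroup $P$ of the generic fibre of $\operatorname{Aut}E$ defines a subbundle $\mathfrak p\subset\operatorname{ad}E_{\mathbf a}$. Let $d_{E,P}(\mathbf a)$ be its degree on $\mathcal C$. The canonical reduction is unique [Be], hence $\Gamma$-invariant. So $E$ is semistable exactly when all $d_{E,P}(\mathbf a)\le0$.

By the Iwasawa decomposition, we can trivialize $E$ near each $y$ so that $P$ contains the standard torus. The description of the lattices then gives
$$d_{E,P}(\mathbf a)=d_0+\sum_y\langle\rho_{P,y},a_y\rangle,\qquad d_0\in\tfrac16\mathbb Z,\tag{3.2}$$
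where $\rho_{P,y}\ne0$ is the sum of the roots of $P$ in that trivialization. The zero sets of these functions form a locally finite family of hyperplanes, called *walls*. For tame $\mathbf a$ on no wall, $\mathcal X^{ss}_{\mathbf a}$ depends only on the chamber of $\mathbf a$.

**Lemma 3.2.** *Let $\mathbf a$ be tame.*

(a) *$\mathcal X^{ss}_{\mathbf a}=[Q/T]$, where $Q$ is smooth and has a projective good quotient $M$. A positive multiple of $\Theta_{\mathbf a}$ descends to an ample line bundle on $M$.*

(b) *Let $\mathcal X^\circ\subset[Q/T]$ be the open locus of $T$-stable points whose stabilizer is the finite étale group $Z_\xi$ of global central automorphisms. Then $\mathcal X\setminus\mathcal X^\circ$ has codimension at least $\delta(\mathbf a)-1$.*

*Proof.* (a) Since $p>2h-2$, a $G$-bundle on $Y$ is semistable if and only if its adjoint bundle is [IMP]. So $\mathrm{Bun}_G(Y)^{ss}$ has an adequate moduli space $M_G$, affine over the moduli space of semistable vector bundles. It is proper by semistable reduction [He1], hence finite over that space. In particular, the inverse determinant of cohomology is ample on it.

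Fix an unramified marking $y$. Frame the bundles along the fibre of $Y$ over $y$. This gives a torsor $\widetilde Q\to\mathrm{Bun}_G(Y)^{ss}$ under a product $A$ of copies of $G$. An endomorphism of a semistable vector bundle is determined by its value at one point. Hence $\widetilde Q$ is an algebraic space. It is adequately affine over $M_G$, so it is affine over $M_G$ [Al, Theorem 4.3.1].

The group $A\rtimes\Gamma$ acts on $\widetilde Q$. The local type at $y$ gives a section $\Gamma\to A\rtimes\Gamma$, and for this action $A^\Gamma=T$. The semistable equivariant bundles of that local type form $[\widetilde Q^\Gamma/T]$. So $\mathcal X_{\mathbf a}^{ss}=[Q/T]$ with $Q$ open and closed in $\widetilde Q^\Gamma$.

It remains to show that $\widetilde Q^\Gamma/\!/T\to M_G$ is finite, which is a form of a theorem of Luna. Over a $\Gamma$-stable affine open subset of $M_G$, embed $\widetilde Q$ in a representation $V$ of $A\rtimes\Gamma$. It suffices to show that $V^\Gamma/\!/T\to V/\!/A$ is finite. By graded Nakayama, we need that a nonzero $A$-unstable vector $v\in V^\Gamma$ is $T$-unstable. Kempf's optimal cocharacters for $v$ form a $\Gamma$-stable torsor under a unipotent group. As $|\Gamma|$ is prime to $p$, one of them is fixed, and it lies in $T$.

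(b) Let $E\notin\mathcal X^\circ$. We find a proper subgroup scheme $\mathbf H\subset\operatorname{Aut}E_{\mathbf a}$ of maximal rank with $\deg\mathfrak h\ge0$.

* If $E$ is unstable, take its canonical parabolic.
* If $E$ is semistable but not $T$-stable, a nontrivial cocharacter of $T$ has a limit. The Rees construction gives a parabolic whose Levi bundle induces this semistable limit, so the parabolic has degree zero.
* Otherwise, take the connected centralizer of the group of global automorphisms, which is a noncentral subgroup scheme of $T$. This centralizer is reductive, so it has degree zero.

In each case $\mathbf H$ contains $T_y$ at every marking. Hence $\mathcal N=\operatorname{ad}E_{\mathbf a}/\mathfrak h$ has no invariants at the stacky points. Its ages at an unramified $y$ are values of positive affine roots at $a_y$.

The normalizer of $\mathbf H$ is smooth with Lie algebra $\mathfrak h$. So the pairs $(E,\mathbf H)$ form a smooth stack of local dimension $-\chi(\mathfrak h)$, representable over $\mathcal X$. By Riemann–Roch on $\mathcal C$, its image has codimension at least
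$$-\chi(\mathcal N)=(g-1)\operatorname{rk}\mathcal N-\deg\mathcal N+\sum_y\operatorname{age}_y\mathcal N\ \ge\ (\delta(\mathbf a)-1)\operatorname{rk}\mathcal N.\qquad∎$$

For vector bundles, the fact that one full flag forces linearly reductive stabilizers is observed in [SZ].

**Proposition 3.3.** *Let $B$ be a line bundle with all degrees positive and with $\mathbf a(B)$ on no wall. For any line bundle $L$ and all $r\gg0$,*
$$H^i(\mathcal X,L\otimes B^r)=0\qquad(0<i<\delta(B)-1).$$

*Proof.* Write $\mathbf a(B)$ as a rational convex combination of tame points of its chamber. They have the same $\mathcal X^{ss}$ and $M$. So a power of $B$ descends to an ample bundle on $M$. Pushforward to $M$ is exact, so Serre vanishing gives the assertion on $\mathcal X^{ss}$.

Taking the tame points arbitrarily close to $\mathbf a(B)$ shows that the unstable locus has codimension at least $\delta(B)-1$. Restriction to $\mathcal X^{ss}$ is therefore injective in the stated degrees. ∎

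## 4. The Steinberg bundle and rigidity

From now on, every marked curve has more than $12h$ unramified markings. Put $\mathbf a^0=\mathbf a(\omega^{-1})$, so that $\delta(\mathbf a^0)>4$.

The point $\mathbf a^0$ is tame. At unramified markings, its root values are $1/h^\vee$, $1/2h^\vee$ or $1/3h^\vee$. At ramified markings there are finitely many possibilities, which we take into account in $N(G)$. We use $Q$, $M$ and $\mathcal X^\circ$ for this weight. Thus $\mathcal X^\circ$ is Deligne–Mumford, and its complement has codimension greater than $3$.

Fix an element $\chi$ of the root lattice that is not orthogonal to the root sum of any proper parabolic containing $T$. For a power $q$ of $p$, consider
$$\mathcal L=\omega^{(1-q)/2}\otimes\psi,\qquad\psi=\mathcal O\ \text{ or }\ \psi=\chi_{y_0},$$
where $y_0$ is an unramified marking. The twist $\chi_{y_0}$ serves only to avoid walls.

Let $F:\mathcal X\to\mathcal X'$ be the relative $q$-Frobenius. A prime denotes Frobenius twist, so $\mathcal X'=\mathcal X_{\xi'}$. Put $\mathcal S=F_*\mathcal L$.

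**Lemma 4.1.** *Work over an algebraically closed field or over $k[[t]]$. Then $R^jF_*\mathcal L=0$ for $j>0$, and $\mathcal S$ is a vector bundle whose formation commutes with passage to fibres.*

*Let $S$ be a nonempty set of unramified markings, excluding $y_0$ if $\psi\ne\mathcal O$. Then $\mathcal S$ is trivial on $\mathrm{Fl}'_S$. Hence its pullback is $W\otimes\mathcal O$ for a representation $W$ of $H'_S$, free of finite rank over the base.*

*Proof.* The map $F$ is proper, although not representable, so the sheaves $R^jF_*\mathcal L$ are coherent. For $\alpha$ at a point of $S$, factor $F$ as
$$\mathcal X\to\mathcal X'\times_{\mathcal X'_\alpha}\mathcal X_\alpha\to\mathcal X'.$$
The first map is the relative Frobenius of the $\mathbb P^1$-bundle $\pi_\alpha$. We have $\deg_\alpha\mathcal L=q-1$, and $F_*\mathcal O(q-1)=\mathcal O^{\oplus q}$ on $\mathbb P^1$. Flat base change therefore gives
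$$R^jF_*\mathcal L=\pi_\alpha'^{\,*}\,R^jF_{\alpha*}(\pi_{\alpha*}\mathcal L),\tag{4.1}$$
where $F_\alpha$ is the Frobenius of $\mathcal X_\alpha$.

Over an algebraically closed field, (F1) and (F2) show that any two points are joined by a chain of such $\alpha$-lines. By (4.1), each $R^jF_*\mathcal L$ has constant fibre dimension, so it is locally free. It vanishes for $j>0$, because $F$ is finite on $\mathcal X^\circ$.

Over $k[[t]]$, apply $RF_*$ to $0\to\mathcal L\xrightarrow{t}\mathcal L\to\mathcal L/t\to0$. The first assertions follow from the two fibres and Nakayama's lemma.

Finally, (4.1) shows inductively that $\mathcal S$ is trivial on every Bott–Samelson tower. By normality it is trivial on every Schubert variety. These trivializations are compatible once normalized at the base point. ∎

Over a field, call $\mathcal L$ *$F$-split* if $\mathcal O$ is a direct summand of $\mathcal S$. Call it *weakly $F$-split* if $\mathcal O$ is a direct summand of a bundle with a finite filtration whose successive quotients are all isomorphic to $\mathcal S$.

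By duality for Frobenius on $\mathcal X^\circ$, and extension across its complement, $\mathcal L$ is $F$-split exactly when there are sections
$$s\in H^0(\mathcal L),\quad s'\in H^0(\omega^{1-q}\otimes\mathcal L^{-1})\quad\text{with}\quad\operatorname{Tr}(ss')\ne0.\tag{4.2}$$
The Cartier trace $\operatorname{Tr}(ss')$ is a constant. In étale coordinates $u_1,\dots,u_d$ centred at a Deligne–Mumford point, it is the coefficient of $(u_1\cdots u_d)^{q-1}(du)^{1-q}$. The condition is unaffected by field extension.

**Proposition 4.2 (rigidity).** *Let $\xi$ be a marked curve over $R=k[[t]]$. If $\mathcal L$ is $F$-split on the generic fibre, then it is weakly $F$-split on the special fibre.*

*Proof.* Choose an unramified marking $x\ne y_0$, and let $H=H'_{\{x\}}$, with special fibre $H_0$. Let $W$ be the representation from Lemma 4.1.

The special fibre of $\mathcal X'$ is an irreducible divisor. So the generic maps $\mathcal O\to\mathcal S\to\mathcal O$ extend after multiplication by powers of $t$. We obtain $H$-equivariant maps
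$$R\to W\to R$$
whose composite is $t^a$ for some $a\ge0$.

Put $R_a=R/t^{a+1}$. A smooth affine curve with disjoint sections has no nontrivial infinitesimal deformations, and étale torsors deform uniquely. Hence the restriction of $\xi'$ to $X'\setminus x$ is constant over $R_a$. Thus
$$H\otimes_RR_a\cong H_0\otimes_kR_a,$$
by an isomorphism lifting the identity.

Consequently $W_a=W/t^{a+1}W$ is a finite-dimensional $k$-representation of $H_0$, and the action commutes with $t$. The subrepresentations $t^jW_a$ have successive quotients $W/tW$. The composite
$$k\hookrightarrow R_a\to W_a\to R_a\xrightarrow{\ \text{coefficient of }t^a\ }k$$
is the identity, and every arrow is $H_0$-equivariant. Now pass to associated vector bundles using (F2). This operation is exact, and it sends $W/tW$ to $\mathcal S$ and $k$ to $\mathcal O$. ∎

**Proposition 4.3.** *Suppose that $\omega^{(1-q)/2}\otimes\chi_{y_0}$ is weakly $F$-split for all large $q$. If $L$ is dominant and $\mu=[L]-\frac12[\omega]$, then*
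$$H^i(\mathcal X,L)=0\qquad(0<i<\delta(\mu)-1).$$

*Proof.* Fix $i$ in this range, and write $\mathcal L=\omega^{(1-q)/2}\otimes\chi_{y_0}$. For any line bundle $N$, the projection formula gives
$$H^i(\mathcal X',N'\otimes\mathcal S)=H^i(\mathcal X,N^q\otimes\mathcal L).$$
Vanishing of $H^i$ passes to extensions and summands. Hence
$$H^i(N^q\otimes\mathcal L)=0\ \Longrightarrow\ H^i(N)=0.\tag{4.3}$$

Put $B=L^{q-1}\otimes\mathcal L$, of class $(q-1)\mu+\chi_{y_0}$. By Lemma 3.1, the points $\mathbf a(B)$ approach $\mathbf a(\mu)$ as $q\to\infty$, along a line in the $y_0$-factor with direction dual to $\chi$. By (3.2) and the choice of $\chi$, this line lies in no wall. So for large $q$, the point $\mathbf a(B)$ lies on no wall and $i<\delta(B)-1$.

Define $L_0=L$ and $L_{j+1}=L_j^q\otimes\mathcal L$. Then $L_j=L\otimes B^{(q^j-1)/(q-1)}$. Proposition 3.3 gives $H^i(L_j)=0$ for large $j$. Descend using (4.3). ∎

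## 5. Splitting in genus zero

Fix a power $m$ of $2$ with $m\ge12h+4$, and put $n=m+2$. A *block* is a marked curve
$$(\mathbb P^1,\ \{0,\infty\}\cup\mu_m,\ \mathcal P)$$
with at most four ramified markings. There are finitely many blocks, and each lifts to characteristic zero.

**Proposition 5.1.** *On every block, $\omega^{(1-q)/2}\otimes\psi$ is $F$-split for all large $q$.*

The stack $\mathcal X^\circ$ is a $Z_\xi$-gerbe over a smooth open subset $M^\circ$ of the normal variety $M$. The complement of $M^\circ$ has codimension at least two, since a divisor there would pull back to a divisor outside $\mathcal X^\circ$. Hence $-K_M$ is an ample $\mathbb Q$-Cartier divisor. Both $\omega$ and $\psi$ descend to $M^\circ$.

Recall that $(M,\Delta)$ is *globally $F$-regular* if, for each effective divisor $C$ and all large $q$, the map
$$\mathcal O\to F_*\mathcal O(\lceil(q-1)\Delta\rceil+C)$$
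splits [SS, Proposition 3.8]. It suffices to prove the following.

> **(∗)** For some $r>0$ and some nonzero section $d$ of $\omega^{-r}$, the pair $(M,\frac1{2r}\operatorname{div}d)$ is globally $F$-regular.

Indeed, by ampleness we can choose nonzero sections $s_b$ of $\omega^{-b}\otimes\psi$ for $r$ consecutive positive integers $b$. For large $q$, write $(q-1)/2=jr+b$. The divisor of $s=d^js_b$ is at most $\frac{q-1}{2r}\operatorname{div}d+\sum_b\operatorname{div}s_b$. So $s:\mathcal O\to F_*\mathcal L$ splits on $M^\circ$. The splitting pulls back to $\mathcal X^\circ$ and extends to $\mathcal X$.

### 5.1. The general case

Consider a block over $\overline{\mathbb Q}$. Then $M$ is étale locally toric and $\mathbb Q$-Gorenstein, hence klt. For $r$ large and divisible and $d$ general, $(M,\frac1{2r}\operatorname{div}d)$ is a klt log Fano pair. By [SS, Theorem 1.2], its reductions at almost all primes are globally $F$-regular.

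Spread out $\mathcal X^\circ\to M^\circ\subset M$ and the line bundles over a ring of $S$-integers. The semistable locus is of finite type over this ring, and the unstable locus has codimension at least two in each fibre by Lemma 3.2. So both open subsets have complements of codimension at least two in almost all fibres. The preceding argument then applies to the reduction of $M$.

Choose $N(G)$ larger than the finitely many primes excluded for the finitely many blocks. This is the last condition on $N(G)$.

### 5.2. The split case

Now $\Sigma=1$ and $p>2h$. We first show that $\omega^{(1-p)/2}$ is $F$-split. Let $\Lambda$ be the ring of Witt vectors of $k$, let $G^\vee$ be the dual group, and let $G_1$ be the Frobenius kernel of $G$. Write $\nabla(\lambda)$ for the dual Weyl module, and put $\mathrm{St}=\nabla((p-1)\rho)$.

**Step 1: an oper.** Consider the hypergeometric equation with
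$$(a,b;c)=\left(\tfrac{1-p}2,\ \tfrac{1-3p}2;\ 1-p\right).$$
Its three exponent differences equal $p$. Both standard solutions at $0$ terminate, so it has trivial monodromy.

Modulo $p$ it is the Legendre equation. Its $p$-curvature is nonzero and nilpotent. The Deuring polynomial is a solution, with $(p-1)/2$ distinct roots different from $0$ and $1$.

Pull back the associated $PGL_2$-oper by the $m$-th power map. Then induce along the principal homomorphism $PGL_2\to G^\vee$, which is defined over $\mathbb Z_{(p)}$ [Se]. We obtain a $G^\vee$-oper $\tau$ over $\Lambda$ with monodromy-free generic fibre. Its singularities have type $(mp-1)\rho$ at $0$ and $\infty$, and type $(p-1)\rho$ at $\mu_m$. Let $\sigma$ be its reduction.

Call the preimages of the Deuring roots *supersingular*. There are $(n-2)(p-1)/2$ of them. Now choose a new coordinate $z$ so that $\infty$ is neither marked nor supersingular modulo $p$. Let $z_1,\dots,z_n$ be the markings.

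The $p$-curvature of $\sigma$ is generically regular nilpotent. A horizontal Borel reduction must contain it. So $\sigma$ has a *unique* horizontal Borel reduction, namely the one induced by the Deuring solution. At supersingular points it coincides with the oper Borel.

**Step 2: integral Gaudin operators.** Since $p>h$, opers have a canonical form $\partial+p_{-1}+\sum_jv_j(z)p_j$ over $\Lambda$. Let $\mathbb V=U(t^{-1}\mathfrak g_\Lambda[t^{-1}])$ be the vacuum module at the critical level.

The Feigin–Frenkel theorem identifies $\mathbb V[1/p]^{G[[t]]}$ with the functions on opers on the disc. Under this identification, the Harish-Chandra projection is the Miura map [Fr1, Ch. 8]. Let $S_j$ correspond to $v_j(0)$. Its Harish-Chandra projection is integral.

We claim that $S_j\in\mathbb V$. Otherwise, clearing denominators and reducing gives a nonzero invariant in $\mathbb V/p$ with zero Harish-Chandra projection. Its symbol is a nonzero $G[[t]]$-invariant polynomial on $\mathfrak g[[t]]$ that vanishes on $\mathfrak t[[t]]$. This is impossible, because every series with regular semisimple constant term is conjugate into $\mathfrak t[[t]]$. (For the modular centre, see [ATV, DL].)

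Let $u\in\Lambda$ be distinct from the $z_i$ modulo $p$. Let $S_j(u)\in U(\mathfrak g_\Lambda)^{\otimes n}$ be the image of $S_j$ under
$$xt^{-r}\mapsto\sum_i(z_i-u)^{-r}x^{(i)}.$$
These Gaudin operators commute with each other and with $G$. We use the following theorem in characteristic zero ([FFR, Fr2], completed by Rybnikov [Ry]).

> The joint eigenvalues of the $S_j(u)$ on highest weight vectors of weight $\nu$ in $\bigotimes_iV_{\lambda_i}$ are exactly the values $v_j(u)$ of the monodromy-free opers with singularities of type $\lambda_i$ at $z_i$ and $-w_0\nu$ at $\infty$.

Other sign conventions change the opers by the involution $-w_0$. This affects nothing below.

The Gaudin operators generate a finite commutative $\Lambda$-algebra acting on $\mathrm{St}_\Lambda^{\otimes n}$. Let $V$ be the direct summand on which they have generalized eigenvalue $\sigma$ modulo $p$. Every oper occurring in $V[1/p]$ is integral and reduces to $\sigma$, by interpolation at the points $u$. Put
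$$W_\sigma=(V/p)^{G_1}.$$

**Step 3: $W_\sigma\ne0$.** The oper $\tau$ is regular at $\infty$, so it occurs on a $G$-invariant vector. Scale this vector to be primitive in the lattice of dual Weyl modules, and reduce it. By the Andersen–Haboush identity [Ja, II.3.19], the result is a nonzero invariant vector of eigenvalue $\sigma$ in
$$\mathrm{St}^{\otimes n}\otimes\big(\nabla((m-1)\rho)^{\otimes2}\big)^{\mathrm{Fr}}.$$
The Lie algebra acts trivially on the last factor, so $W_\sigma\ne0$.

**Step 4: all weights of $V$ are at most $2(p-1)\rho$.** Let $\nu$ be a highest weight of $V[1/p]$. After a finite extension of $\Lambda$, choose a corresponding oper $\widetilde\sigma$. Take its horizontal Borel reduction that agrees with the oper Borel at $\infty$.

The Schubert divisors of $G^\vee/B^\vee$ are indexed by the simple roots $\alpha_j$ of $G$. Let $l_j$ count, with multiplicity, the points of $\mathbb A^1$ where the two Borel reductions meet the $j$-th Schubert condition. The usual count of Bethe roots [Fr2] is
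$$\sum_jl_j\alpha_j=n(p-1)\rho-\nu.\tag{5.1}$$
Explicitly, the developing map has degree $2\rho+n(p-1)\rho-w_0\nu$ by the Plücker formula, and $\infty$ contributes $2\rho+\nu-w_0\nu$.

This horizontal reduction specializes to the unique one for $\sigma$. Write $2\rho=\sum_jb_j\alpha_j$. The principal $\mathbb P^1\subset G^\vee/B^\vee$ meets the $j$-th Schubert divisor only at the base point, with multiplicity $b_j$.

Work in the two-dimensional regular local ring at a supersingular point. Represent the horizontal reduction by a $j$-th Plücker vector with coprime entries. Its reduction is a nonzero multiple of a primitive Plücker vector for $\sigma$. Hence the coordinate defining the Schubert divisor reduces to a nonzero function vanishing to order at least $b_j$. By Weierstrass preparation, that coordinate has at least $b_j$ zeros in the residue disc.

Summing over the supersingular points gives $l_j\ge b_j(n-2)(p-1)/2$. Then (5.1) yields
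$$\nu\le n(p-1)\rho-(n-2)(p-1)\rho=2(p-1)\rho.$$

**Step 5: $G$ acts trivially on $W_\sigma$.** The module $V/p$ is a summand of $\mathrm{St}^{\otimes n}$. It is therefore free over the restricted enveloping algebra of $\mathfrak n^-$. So a $G_1$-invariant vector of weight $\eta$ has the form $\prod_{\beta>0}f_\beta^{p-1}v$, where $v$ has weight $\eta+2(p-1)\rho$.

Step 4 gives $\eta\le0$. The weights of $W_\sigma$ are stable under the Weyl group, so they are all zero. Thus the action is trivial.

**Step 6: $\omega^{(1-p)/2}$ is $F$-split.** Take $q=p$, $\psi=\mathcal O$ and $S=D$ in Lemma 4.1. The stack $\mathcal X$ contains $[(G/B)^n/G]$ as an open substack. On $G/B$ we have $F_*\mathcal O((p-1)\rho)=\mathrm{St}\otimes\mathcal O$. Therefore, as a module for the constant subgroup $G'\subset H'_D$,
$$W=(\mathrm{St}^{\otimes n})^{G_1}.$$

The Gaudin operators on $W$ come from endomorphisms of $\mathcal S$, by the construction of [BD]. To recall it, add infinite level structure at $u$. The affine Lie algebra acts on sections of $\mathcal L$, linearly over $p$-th powers, at level $(p-1)h^\vee\equiv-h^\vee$. So the invariant vectors $S_j$ act on the $G[[t]]$-invariant sections, which form $\mathcal S$. On the locus of trivial bundles, invariance under $\mathfrak g(\mathbb P^1\setminus u)$ identifies this action with $S_j(u)$.

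It follows that $W_\sigma$ is a direct summand of the $H'_D$-module $W$. The kernel of its action is a closed normal subgroup containing $G'$. Taking commutators with the constant torus shows that the kernel contains all root subgroups, with coefficients in any base change of $\mathcal O(X'\setminus D')$. By the big cell decomposition, it contains the formal neighbourhood of the identity.

By Lemma 2.1, $H'_D$ acts trivially on $W_\sigma$. Since $W_\sigma\ne0$, the bundle $\mathcal O$ is a summand of $\mathcal S$.

**Step 7: proof of (∗).** Take $s,s'$ as in (4.2) with $q=p$. Put $C=\operatorname{div}(ss')$ on $M$ and $\Delta=C/(2(p-1))$. Then $\mathcal O\to F_*\mathcal O(C)$ splits. Iterating gives a splitting of the $p^2$-Frobenius along
$$(p+1)C\ \ge\ (p^2-1)\Delta+C.$$
The open set $M\setminus C$ is affine. Its ring is a direct summand of a regular ring by Lemma 3.2(a), so it is strongly $F$-regular. By [SS, Theorem 3.9], these two facts imply that $(M,\Delta)$ is globally $F$-regular. This proves Proposition 5.1. ∎

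## 6. The generic curve

Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$, residue field $k$ and fraction field $K$. In the next lemma, $\mathcal Y$ is one of two stacks over $R$:

* $\mathcal X_\xi$ for a marked curve over $R$; or
* the stack of $\mathbf G$-torsors with fixed local types on a tame twisted nodal curve over $R$, with geometric generic fibre of the form $\mathcal X_\xi$.

**Lemma 6.1.** *Let $L$ be a line bundle on $\mathcal Y$, and fix $E\in\mathcal Y(R)$. For every formal section $\hat s\in\varprojlim_rH^0(\mathcal Y_{R/\varpi^r},L)$, there is a section on $\mathcal Y_K$ with the same Taylor expansion along $E$.*

*Proof.* Choose a set $S$ of disjoint sections, one through a smooth unmarked point of each component of the special curve. Let $\mathrm{Gr}$ be the ind-projective $R$-scheme of modifications of $E$ along $S$. Let $H$ be the ind-group of automorphisms of $E$ away from $S$.

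By the theorem on formal functions, $\hat s$ pulls back to an algebraic section $\tilde s$ on $\mathrm{Gr}$. It is invariant under $H(B)$ for every finite $R$-algebra $B$, since this can be checked modulo all powers of $\varpi$.

Write $H$ as a union of $R$-schemes of finite type. Their infinitesimal neighbourhoods of the identity section are finite over $R$. So the stabilizer of $\tilde s_K$ contains the formal neighbourhood of the identity. By Lemma 2.1 and (F2), $\tilde s_K$ descends to $\mathcal Y_K$.

The complement of $S$ has affine coarse space. Hence every infinitesimal deformation of $E$ is trivial there and lifts to $\mathrm{Gr}$. This gives the equality of Taylor expansions. ∎

Call $\xi$ over $k$ *well marked* if there is a stable $D$-marked curve $X_\infty$ of genus $g$ with the following two properties.

* Every component is smooth and, with its special points, is isomorphic to $(\mathbb P^1,\{0,\infty\}\cup\mu_m)$.
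* Every component carries at most three nodes and at most one marking that is ramified in $\xi$.

Any $\xi$ becomes well marked after adding unramified markings, and the number added can be arbitrarily large. Indeed, take a large connected loopless graph with first Betti number $g$ and valences at most three. Put at most one old marking on each vertex, and fill up with new ones.

**Proposition 6.2.** *If $\xi$ is well marked, then $\mathcal L=\omega^{(1-q)/2}\otimes\chi_{y_0}$ is weakly $F$-split for all large $q$.*

*Proof.* The stack $\overline{\mathcal M}_{g,D}$ is smooth and irreducible. Choose two $k[[t]]$-points, centred at $(X,D)$ and at $X_\infty$, that both send the generic point to the generic point. They are obtained by sending étale coordinates to algebraically independent power series.

The torsor $\mathcal P$ extends over the first family. By Proposition 4.2, it suffices to prove that $\mathcal L$ is $F$-split on its geometric generic fibre. The two generic curves become isomorphic over a common field extension, and $\Sigma$-torsors are unaffected by extensions of algebraically closed fields. So we may transfer the torsor to the second family and work there.

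*The degeneration.* After a finite extension $R$ of $k[[t]]$, the torsor extends to a balanced twisted curve $\mathcal C/R$ [ACV]. Enlarging $R$ and the stabilizers, we may assume that all stabilizers are $\mu_e$, where $e$ is prime to $p$ and clears the denominators of all the canonical weights $a^0$.

Let $\mathcal Y$ classify $\mathbf G$-torsors on $\mathcal C$ with local type $a^0$ at each marking and on one chosen branch of each node. It is smooth over $R$, and its geometric generic fibre is the stack under study.

Let $\mathcal X_v$ be the stack attached to a component $v$ of the special curve. Each component is a block. The local type at a node has a torus as automorphism group. So gluing exhibits the special fibre as a torsor
$$\pi:\mathcal Y_0\to\prod_v\mathcal X_v$$
under the product $\mathbb T$ of these tori. In particular, $\omega_{\mathcal Y_0}=\pi^*(\boxtimes_v\omega_v)$.

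*Vanishing of $H^1$.* Put $\mathcal L^\pm=\omega^{(1-q)/2}\otimes\chi_{y_0}^{\pm1}$ on $\mathcal Y$. On $\mathcal Y_0$, this is the pullback of a product $\boxtimes_v\mathcal L_v^\pm$. We have
$$H^1(\mathcal Y_0,\mathcal L^\pm)=\bigoplus_{\eta\in X^*(\mathbb T)}H^1\Big(\prod_v\mathcal X_v,\ \boxtimes_v\mathcal L^\pm_v(\eta)\Big).\tag{6.1}$$
Here $\eta$ twists the two branches of each node by inverse characters. This formula, and the Künneth formula in degrees at most one, can be checked on the quasi-compact open substack $\prod_v\mathcal X_v^\circ$, whose complement has codimension at least three.

At a node with branch coordinates $u_1,u_2$, put $u_2=u_1^{-1}$. The groups $G[[u_1]]^{\mu_e}$ and $G[[u_2]]^{\mu_e}$ then become completions of opposite Iwahori subgroups. Their simple roots are negatives of each other. So twisting by inverse characters gives the *same* list of degrees on the two branches.

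For large $q$, all degrees at markings are positive. Since the graph has no loops, each summand of (6.1) therefore falls into one of two cases.

* At least two factors are not dominant. Those factors have no sections, so the summand vanishes by Künneth.
* Every factor is dominant. Each factor has equal degrees at each of at least $n-5>12h$ unramified markings. Propositions 5.1 and 4.3 show that its $H^1$ vanishes, and so does the summand.

Thus $H^1(\mathcal Y_0,\mathcal L^\pm)=0$.

*Lifting the splitting.* By Proposition 5.1, choose $s_v,s'_v$ as in (4.2) on every block. Their products pull back to sections $s_0,s'_0$ of $\mathcal L^+,\mathcal L^-$ on $\mathcal Y_0$. On a torus, the $(1-q)$-th power of the logarithmic volume form has trace one. Hence $\operatorname{Tr}(s_0s'_0)\ne0$ at any point $E_0$ over $\prod_v\mathcal X_v^\circ$.

Since $H^1$ vanishes, both sections lift formally. Lift $E_0$ to $E\in\mathcal Y(R)$ and apply Lemma 6.1. The Taylor coefficient that computes the trace is a unit of $R$. So (4.2) holds on $\mathcal Y_K$. ∎

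## 7. Proofs of the main results

**Proof of Theorem A.** Let $L$ be dominant on $\mathcal X_\xi$, and fix $i>0$. Add unramified markings. By (3.1), $L$ has the same list of degrees $(\ell,0,\dots,0)$ at every new marking, with $\ell\ge0$. So each new marking contributes the same positive amount to $\delta([L]-\frac12[\omega])$.

We may therefore arrange that $\xi$ is well marked and that this number exceeds $i+1$. Propositions 6.2 and 4.3 give $H^i(\mathcal X_\xi,L)=0$. ∎

Theorem B follows from the next statement and the reduction in §2.

**Theorem 7.1.** *Let $L$ be dominant on $\mathcal X_\xi$, and lift $\xi$ to the Witt vectors of $k$. After a finite extension $R$, the bundle $L$ lifts to $\mathcal X_R$. The module $H^0(\mathcal X_R,L)$ is free of finite rank, and its formation commutes with passage to both fibres.*

*Proof.* In characteristic zero there is a line bundle of central charge one [DH, Theorem D]. After a finite extension, it is defined over $K$ and extends to the regular stack $\mathcal X_R$. Its reduction has the same degrees. By (F3), this reduction and the character bundles generate $\operatorname{Pic}\mathcal X_k$. So $L$ lifts.

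Put $\widehat H=\varprojlim_rH^0(\mathcal X_{R/\varpi^r},L)$. This module is complete and torsion-free. Since $H^1(\mathcal X_k,L)=0$, we have $\widehat H/\varpi=H^0(\mathcal X_k,L)$. The latter is finite-dimensional by Lemma 3.2(a). Hence $\widehat H$ is free of finite rank.

The fibres of $\mathcal X_R$ are smooth and irreducible. So algebraic and formal sections are determined by their Taylor expansions along the trivial torsor, and every section on $\mathcal X_K$ becomes integral after scaling.

Given $\hat s\in\widehat H$, let $s$ be the section on $\mathcal X_K$ from Lemma 6.1. Choose $a$ such that $\varpi^as$ is integral. Its completion is $\varpi^a\hat s$, so it vanishes modulo $\varpi^a$, and $s$ itself is integral. Thus $H^0(\mathcal X_R,L)=\widehat H$ and $\widehat H\otimes_RK=H^0(\mathcal X_K,L)$. ∎

For outer forms, the characteristic zero space is a space of twisted conformal blocks [DH]. The dimension formulas of [DM, HK] therefore hold for $p>N(G)$ wherever they hold in characteristic zero.

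**Proof of Proposition C.** Let $a$ be a vertex of the alcove of $E_8$ whose mark is $p$. Let $G_a\subset E_8$ be the semisimple subgroup with roots $\{\beta:\beta(a)\in\mathbb Z\}$. Its centre is $\mu_p$.

Over the Witt vectors $\Lambda$, let $\mathcal G_0$ be constant on $\mathbb G_m$, with the opposite parahorics attached to $a$ at $0$ and $\infty$. By the Birkhoff decomposition, in either fibre $BG_a$ is an open substack of $\mathrm{Bun}_{\mathcal G_0}$ whose complement is an irreducible divisor $\Delta$.

Obtain $\mathcal G$ by adding, at $1$, the parabolic structure attached to the highest root $\theta$. Put $L_j=\mathcal O(j\Delta)\otimes\theta_1$. Since $\nabla(\theta)=\mathfrak e_8$ in every characteristic, on either fibre we have
$$\bigcup_jH^0(\mathrm{Bun}_{\mathcal G},L_j)=(\mathfrak e_8)^{G_a}.$$
The right side is zero in characteristic zero. In characteristic $p$ it contains $\operatorname{Lie}\mu_p\ne0$.

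So for large $j$, the bundle $L_j$ has a nonzero section in characteristic $p$, and in particular it is dominant. It has no nonzero section in characteristic zero. If its $H^1$ vanished in characteristic $p$, the section would lift formally and give a nonzero $G_a$-invariant in $\mathfrak e_{8,\Lambda}$. This is impossible. ∎
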